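\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\Rc}{\check R}
\newcommand{\id}{{\rm id}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\coev}{{\rm coev}}
\newcommand{\Exp}{{\rm Exp}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\ch}{\mathsf{c}}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\proof}{\medskip\noindent{\it Proof.}\quad}
\newcommand{\Remark}{\medskip\noindent{\it Remark.}\quad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{center}
{\Large\bf The Dilute $A_3$ Model is\\[2mm] the Level Two Face Model of Type $E_8$}
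\vskip6mm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Boltzmann weights of the dilute $A_3$, $A_4$ and $A_6$ models
are connection matrices of level two vertex operators for the quantum affine
algebras of type $E_8$, $E_7$ and $E_6$. For $A_3$, we realize the irreducible
modules of the deformed Virasoro algebra as multiplicity spaces of
$U_q(E_8^{(1)})$ and identify its eight fused currents with the eight
fundamental modules. This proves the truncation of currents conjectured by
Hara, Jimbo, Konno, Odake and Shiraishi, and explains their `$T$-system'.
\end{abstract}

\section{Introduction}

Zamolodchikov \cite{Za} found that the critical Ising model in a magnetic field
scales to a theory of eight particles governed by the root system $E_8$.
He conjectured that the same universality class contains a solvable lattice
model built on $E_8$ (see \cite{BNW}). The solvable model that was then
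discovered, the dilute $A_3$ model \cite{WNS,WPSN}, comes instead from the
algebra $A^{(2)}_2$ \cite{Ku}. Nothing in its definition refers to $E_8$, but
two groups of observations point to it.
\begin{itemize}
\item[i)] Under a string hypothesis, Bazhanov, Nienhuis and Warnaar \cite{BNW}
obtained for this model the thermodynamic equations proposed in \cite{BR} for
$E_8$ at level two. They noted that a direct relation with $E_8$ was missing.
The configuration sums \cite{WP} and the functional relations \cite{Su1} also
have $E_8$ form. The dilute $A_4$ and $A_6$ models show similar traces of $E_7$
and $E_6$ \cite{BS,Su2}.
\item[ii)] Hara, Jimbo, Konno, Odake and Shiraishi \cite{HJKOS} bosonized the
model and found in it the deformed Virasoro algebra (DVA) of type $A^{(2)}_2$
\cite{BL}. They conjectured that its $n$-th and $(5-n)$-th fused currents are
proportional. From this they derived relations among eight currents which look
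like the $T$-system of $E_8$ with one term absent. They left the reason open.
\end{itemize}

We explain both in terms of the quantum affine algebra $U_q(E_8^{(1)})$.
The following results hold for all values $0<x<1$ of the elliptic parameter.
\begin{itemize}
\item[(A)] The dilute $A_3$ model {\it is} the level two face model of
$U_q(E_8^{(1)})$ for the $249$-dimensional module. That is, its weights are the
connection matrices of Frenkel and Reshetikhin \cite{FR}. The corresponding
statements hold for $(A_4,E_7)$ and $(A_6,E_6)$ (Theorem \ref{thm:A}).
\item[(B)] The DVA acts on the tensor square of the basic module and commutes
with the quantum affine algebra (Theorem \ref{thm:DVA}). For $E_8$, the three
multiplicity spaces are the irreducible DVA modules with the highest weights of
the dilute $A_3$ model (Theorem \ref{thm:irr}).
\item[(C)] The eight currents of \cite{HJKOS} come from the eight fundamental
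modules, and the conjectured proportionality holds. Their relations are the
image of the usual $T$-system, one term of which carries no vertex operator of
level one (Theorem \ref{thm:E8}, Corollary \ref{cor}).
\end{itemize}

For vector representations of classical type, the face weights are known
\cite{JMOk} and have been compared with connection matrices \cite{DJO,Ko}.
For $E_8$ the trigonometric $R$ matrix is known \cite{ZJ,WZJ}, but we are not
aware of any earlier computation of elliptic weights. We do not solve the
$q$-KZ equation. The poles of the $R$ matrix and the conformal weights fix the
ranks of the residues of the connection matrices. With these ranks, the
Yang-Baxter equation, unitarity and crossing leave only one solution.

The operator used in (B) was introduced by Jimbo, Miwa and Ohta \cite{JMOh}.
For $\widehat{\mathfrak{sl}}_2$ it is a free fermion, and the DVA of type
$A_1^{(1)}$ is quadratic in it \cite{JS}. In type $E$ it turns out to be the DVA
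current itself.

Section 2 fixes the notation and states (A). Section 3 establishes the analytic
properties of the connection matrices, and section 4 determines them.
Section 5 contains (B) and (C), and section 6 some comments.
A dimension count is given in appendix A, and the level one calculations in
appendix B.

\section{The two families of models}

We treat the following three cases together. Here $h$ is the Coxeter number of
$\g$. The last two columns are explained in subsection \ref{sub:VO}.
$$
\begin{array}{|c|c|c|c|l|l|}\hline
\g&h&L&r&\dim L(\lambda_a)&\Delta_a\\ \hline
E_8&30&3&8/5&1,\ 248,\ 3875&0,\ 15/16,\ 3/2\\
E_7&18&4&5/3&1,\ 133,\ 1539,\ 1463&0,\ 9/10,\ 7/5,\ 3/2\\
E_6&12&6&7/4&1,\ 78,\ 650,\ 650,\ 78,\ 1&0,\ 6/7,\ 9/7,\ 9/7,\ 6/7,\ 0\\ \hline
\end{array}
$$
Fix $0<q<1$. The parameters are related by
\begin{equation}
r=2\,\frac{L+1}{L+2}=\frac{3(h+2)}{2h},\qquad x=q^{h/3},\qquad q=x^{r-3/2}.
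\end{equation}

\subsection{Boltzmann weights}

Put $\Theta_p(z)=\prod_{n\ge0}(1-p^nz)(1-p^{n+1}/z)(1-p^{n+1})$ and
$$
[u]=x^{u^2/r-u}\Theta_{x^{2r}}(x^{2u}),\qquad
[u]_+=x^{u^2/r-u}\Theta_{x^{2r}}(-x^{2u}),\qquad \tau=\pi i/\log x.
$$
The function $[u]$ is odd, satisfies $[u+r]=-[u]$, and has simple zeros on
$r\Z+\tau\Z$. The function $[u]_+$ is even, has period $r$, and is positive for
real $u$.

Heights $a,b\in\{1,\dots,L\}$ are adjacent if $|a-b|\le1$. We write
$\Wb^{ad}_{bc}(u)$ for the weight of a face with opposite corners $a,d$ and
$b,c$, and call the matrix $\Wb^{ad}=(\Wb^{ad}_{bc})_{b,c}$ a block. The dilute
$A_L$ weights are symmetric in $a,d$ and in $b,c$. In the normalization of
\cite{HJKOS} they are
\begin{align*}
&\Wb^{a+1,a-1}_{aa}=1,\qquad
\Wb^{a,a\pm1}_{aa}=\frac{[\pm a+1/2+u]_+[1]}{[\pm a+1/2]_+[1+u]},\\
&\Wb^{a,a+1}_{a,a+1}=-\frac{\sqrt{[a+3/2]_+[a-1/2]_+}}{[a+1/2]_+}\frac{[u]}{[1+u]},\qquad
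\Wb^{aa}_{a+1,a-1}=\sqrt{G_a^+G_a^-}\frac{[u][1/2+u]}{[1+u][3/2+u]},\\
&\Wb^{aa}_{a,a\pm1}=-\sqrt{G_a^\pm}\,\frac{[\pm a-1-u]_+[1][u]}{[\pm a+1/2]_+[1+u][3/2+u]},\\
&\Wb^{aa}_{a\pm1,a\pm1}=\frac{[1]}{[\pm2a+1][1+u]}
\Bigl([\pm2a+1-u]-G_a^\pm\frac{[\pm2a-1/2-u][u]}{[3/2+u]}\Bigr),\\
&\Wb^{aa}_{aa}=\frac{[1]}{[3][1+u]}\Bigl(\frac{[3+u][3/2-u]}{[3/2+u]}
+[u]\sum_\pm G_a^\pm\frac{[a\mp5/2]_+}{[a\pm1/2]_+}\Bigr).
\end{align*}
Here $G_a^\pm=S(a\pm1)/S(a)$ and $S(a)=(-1)^a[2a]/[a]_+$. For even $L$ the
singularity at $[\pm2a+1]=0$ is removable and the limit is understood.

For a family of weights $W$, let $W_j$ act on paths $(a_0,\dots,a_3)$ by the
block $W^{a_{j-1}a_{j+1}}$ in the height $a_j$. The weights $W=\Wb$ satisfy
\cite{WNS,WPSN}
\begin{equation}\label{YB}
\begin{gathered}
W(0)=1,\qquad W(u)W(-u)=1,\\
W_1(u)W_2(u+v)W_1(v)=W_2(v)W_1(u+v)W_2(u).
\end{gathered}
\end{equation}
In terms of $N(u)=[1+u][3/2+u]W(u)$, they also satisfy the crossing relation
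\begin{equation}\label{cross}
\gamma(d,c)\,N^{ac}_{db}(u)=\beta(u)\,\gamma(a,b)\,N^{bd}_{ac}(-3/2-u)
\end{equation}
with $\beta=1$ and $\gamma(a,b)=\sqrt{S(b)/S(a)}$.

A meromorphic function $F$ is said to have {\it exponent}
$\kappa\in{\mathbb R}/\Z$ if
$$F(u+2r)=F(u),\qquad F(u+\tau)=e^{2\pi i\kappa}F(u).$$
If such an $F$ is entire, it is bounded and so constant. It is then zero unless
$\kappa=0$. By inspection,
\begin{equation}\label{expo}
\Wb^{ad}_{bc}\ \mbox{ has exponent }\ (a^2+d^2-b^2-c^2-2)/2r.
\end{equation}

\subsection{The adjoint module and its $R$ matrix}

Let $U=U'_q(\widehat\g)$ have generators $e_i,f_i,t_i^{\pm1}$ and coproduct
$$\Delta e_i=e_i\otimes1+t_i\otimes e_i,\qquad
\Delta f_i=f_i\otimes t_i^{-1}+1\otimes f_i.$$
The node joined to $0$ is numbered $1$. For a finite dimensional module $M$, we
obtain $M_z$ by multiplying $e_0,f_0$ by $z,z^{-1}$.

Let $(a_{ij})$ be the Cartan matrix and $\theta$ the highest root. Read
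$\alpha_0$ as $-\theta$, and put $[n]_q=(q^n-q^{-n})/(q-q^{-1})$. The
fundamental module $V$ at the node $1$ has a basis $v_\alpha,y_j$, indexed by
the roots of $\g$ and the nodes of $\widehat\g$ \cite{BFKL}. The action is
$$
e_iv_{-\alpha_i}=y_i,\qquad e_iy_j=[\,|a_{ij}|\,]_q\,v_{\alpha_i},\qquad
e_iv_\alpha=v_{\alpha+\alpha_i}\quad(\alpha\ne-\alpha_i),
$$
where $v_\beta=0$ if $\beta$ is not a root. The $f_i$ act by the same formulas
with $-\alpha_i$ in place of $\alpha_i$. Let $y^j$ be the basis of the zero
weight space with $e_iy^j=\delta_{ij}v_{\alpha_i}$. Over $U_q(\g)$, $V$ is the
sum of the adjoint module and the trivial module $\C y$, where $y=y^0$.

The $(1,1)$ entry of the inverse of the matrix $([\,|a_{ij}|\,]_q)_{i,j\neq0}$ is
\begin{equation}\label{mu}
\mu=\frac{1}{1+q^h}\sum_{s\in\Sigma}q^{s-1},\qquad \Sigma=\{2,\ h/3+2,\ 2h/3,\ h\}.
\end{equation}
For a rational function $g(q)$, put $\Exp(g;z)=\exp\sum_{n>0}g(q^n)z^n/n$. Let
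$$\Rc(z_1/z_2):V_{z_1}\otimes V_{z_2}\to V_{z_2}\otimes V_{z_1}$$
be the intertwiner fixing $v_\theta\otimes v_\theta$. It is rational, and
satisfies $\Rc(1)=1$, $\Rc(z)\Rc(1/z)=1$ and the Yang-Baxter equation. We use
three further known facts.
\begin{itemize}
\item[(R1)] The poles of $\Rc(z)$ are simple and lie at $z=q^{-s}$,
$s\in\Sigma$ \cite{Fu}. For $z=x^{2u}$ these are $u=3/2-r,\ 1-r,\ -1,\ -3/2$.
\item[(R2)] At a simple pole of the normalized $R$ matrix, a tensor product of
two fundamental modules has two composition factors. One contains the highest
weight. The other, the {\it small factor}, is the image of the residue and is
given by Dorey's rule \cite{Do,YZ,Fu}. In particular the residues of $\Rc$ at
$u=-1,-3/2$ factor through surjections
$$m:V_z\otimes V_{x^2z}\to V_{xz},\qquad \ev:V_z\otimes V_{x^3z}\to\C.$$
\item[(R3)] The universal $R$ matrix followed by the flip is $\rho^+(z)\Rc(z)$,
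where $\rho^+(z)=q^{-2}\Exp((q^{-1}-q)\mu;z)$ \cite{FR,FO}. In particular
$\Rc(0)$ is invertible.
\end{itemize}

\subsection{Vertex operators}\label{sub:VO}

Let $\lambda$ be a dominant integral affine weight, with Dynkin labels
$\lambda(i)$ and classical part $\bar\lambda$. We denote by $V(\lambda)$ the
irreducible highest weight module and by $L(\lambda)$ its top $U_q(\g)$-module.
A vertex operator (VO) is an intertwiner $V(\lambda)\to V(\lambda')\otimes M$,
with $V(\lambda')$ completed in the degree. Its {\it leading term} is its matrix
element between highest weight vectors. By \cite{DJO}, taking leading terms
identifies the VO's with
$$
I_{\lambda'\lambda}(M)=\{v\in M_{\bar\lambda-\bar\lambda'}\mid
e_i^{\lambda'(i)+1}v=0\mbox{ for all }i\}.
$$
Every other matrix element is obtained from the leading term by applying an
element of $U$.

Let $\lambda_1,\dots,\lambda_L$ be the level two weights in the table. They
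exhaust the level two weights with classical part in the root lattice. For
$E_6$ each occurs twice. The numbers
$\Delta_a=(\bar\lambda_a,\bar\lambda_a+2\bar\rho)/(2h+4)$ satisfy
\begin{equation}\label{Delta}
\Delta_a\equiv(a^2-1)/2r\pmod\Z.
\end{equation}

The space $I_{\lambda'\lambda}(V)$ is $\C v_\alpha$ if
$\bar\lambda-\bar\lambda'$ is a root $\alpha$. It is spanned by the $y^i$ with
$\lambda(i)>0$ if $\lambda=\lambda'$, and is zero otherwise. For $E_8$ and
$E_7$ there is therefore one VO up to a scalar,
$$\Phi^{(a,b)}(z):V(\lambda_b)\to V(\lambda_a)\otimes V_z,$$
if $|a-b|\le1$, and none otherwise. We include in it the factor
$z^{\Delta_a-\Delta_b}$.

For $E_6$ we have $\lambda_3=\lambda_4=\Lambda_j+\Lambda_k$, where $j,k$ are
exchanged by the diagram automorphism $\sigma$ fixing $0$. We choose the leading
term $y^j+y^k$ for $\Phi^{(3,3)},\Phi^{(4,4)}$, and $y^j-y^k$ for
$\Phi^{(3,4)},\Phi^{(4,3)}$. The other $\Phi^{(a,b)}$ with $|a-b|\le1$ are
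unique as before. Now $\sigma$ acts on $V$ and on each $V(\lambda_a)$, and only
$\Phi^{(3,4)},\Phi^{(4,3)}$ are odd. Thus the even and odd products of VO's from
$V(\lambda_d)$ to $V(\lambda_a)$ correspond, in some order, to the paths from
$a$ to $d$ and from $a$ to $7-d$.

\begin{thm}\label{thm:A}
The $\Phi^{(a,b)}$ can be multiplied by non-zero constants so that, for
$z_1/z_2=x^{2u}$,
\begin{equation}
\Rc(z_1/z_2)\,\Phi^{(a,c)}(z_1)\Phi^{(c,d)}(z_2)
=\varrho(u)\sum_b\Phi^{(a,b)}(z_2)\Phi^{(b,d)}(z_1)\,\Wb^{ad}_{bc}(u)
\end{equation}
for all analytically continued matrix elements. The scalar $\varrho(u)$ does
not depend on the heights, and is given in \eqref{varrho}.
\end{thm}

\section{Connection matrices}

The formal properties in this section go back to \cite{FR,DJO}. We include
proofs because we need the poles, and the ranks of the residues, block by block.

\subsection{The $q$-KZ equation}

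Put $\zeta=z_2/z_1$ and $p=q^{2h+4}=x^{4r}$. Let
$\eta(\zeta)=\zeta^{1/(h+2)}(1+O(\zeta))$ solve
$\eta(\zeta)=\rho^+(p\zeta)\eta(p\zeta)$. For fixed $a,d$, let $Y(z_1,z_2)$ be
the matrix whose $c$-th column is the leading term of
$\eta(\zeta)\Phi^{(a,c)}(z_1)\Phi^{(c,d)}(z_2)$. The $q$-KZ equation of
\cite{FR}, in the conventions of \cite[Appendix 1]{IIJMNT}, reads
\begin{equation}\label{KZ}
Y(z_1,pz_2)=\Rc(p\zeta)\,Z\,Y(z_1,z_2),\qquad Y(pz_1,pz_2)=Z^2\,Y(z_1,z_2).
\end{equation}
Here $Z$ is the flip followed by
$q^{-\bar\lambda_a-\bar\lambda_d-2\bar\rho}\otimes1$. On the relevant weight
space $Z^2$ is the scalar $p^{\Delta_a-\Delta_d}$.

Apart from power functions, the columns of $Y$ are convergent series in
$\zeta$. Their constant terms are leading terms of compositions
$$L(\lambda_d)\to L(\lambda_c)\otimes V\to L(\lambda_a)\otimes V\otimes V,$$
and these are independent by complete reducibility over $U_q(\g)$. Since
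$\Rc(z)^{\pm1}$ is regular for $|z|<x^3$, equation \eqref{KZ} shows that
\begin{equation}\label{disc}
Y(z_1,z_2)\mbox{ is holomorphic and injective for }0<|\zeta|<x^{3-4r}.
\end{equation}

\begin{lem}\label{lem:dim}
For generic $\zeta$, the leading terms of products of two VO's span
$I_{\lambda_a\lambda_d}(V_{z_1}\otimes V_{z_2})$.
\end{lem}

The proof is in appendix A. The matrix $\Rc$ is an intertwiner, and for $E_6$
it commutes with $\sigma$. So there is a unique matrix $C^{ad}(u)$ with
\begin{equation}\label{conn}
\Rc(z_1/z_2)Y(z_1,z_2)=Y(z_2,z_1)\,C^{ad}(u),\qquad z_1/z_2=x^{2u}.
\end{equation}
The same relation then holds for all matrix elements.

\subsection{Basic properties}

\begin{prop}\label{prop:C}
The matrices $C^{ad}(u)$ have the following properties.
\begin{enumerate}
\item[(i)] $C^{ad}_{bc}$ has exponent $(a^2+d^2-b^2-c^2+3)/2r$. Modulo
$2r\Z+\tau\Z$ it has at most simple poles, at $u=-1,\,-3/2,\,1-r,\,3/2-r$.
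\item[(ii)] The residue of $C^{ad}$ at $-1$ has rank at most one, and vanishes
if $|a-d|=2$. The residue at $-3/2$ has rank at most one, and vanishes if $a\ne d$.
\item[(iii)] $C$ satisfies \eqref{YB}.
\item[(iv)] $C$ satisfies \eqref{cross} with non-zero constants $\gamma(a,b)$
and a meromorphic function $\beta\not\equiv0$ independent of the heights.
\end{enumerate}
\end{prop}

\proof
(i) Replacing $z_2$ by $pz_2$ in \eqref{conn} and using \eqref{KZ}, we get
$ZY(z_1,z_2)=Y(pz_2,z_1)C(u-2r)$. On the other hand \eqref{KZ} gives
$Z^2Y(z_2,z_1)=\Rc(z_1/z_2)ZY(pz_2,z_1)$, which by \eqref{conn} means
$ZY(z_1,z_2)=Y(pz_2,z_1)C(u)$. So $C$ has period $2r$. The powers of $z_1$ in
\eqref{conn} give the exponent $\Delta_a+\Delta_d-\Delta_b-\Delta_c-2/(h+2)$.
Now use \eqref{Delta} and $2/(h+2)=1-3/2r$.

By \eqref{disc}, both matrices $Y$ in \eqref{conn} are holomorphic and injective
in the strip $|{\rm Re}\,u|<2r-3/2$. This strip is wider than a period, so (R1)
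gives the poles.

(ii) The ranks in question are those of $m\circ Y$ and $\ev\circ Y$. Their
images lie in $I_{\lambda_a\lambda_d}(V)$ and $I_{\lambda_a\lambda_d}(\C)$. For
$E_6$ we also need that $m$ and $\ev$ are even. Each is unique up to a scalar,
so it has a definite parity. Each maps the $U_q(\g)$-invariants of $V\otimes V$,
which are even, onto an even line.

(iii) The first two relations follow from those for $\Rc$. Form the three-point
functions with the factor $\prod_{i<j}\eta(z_j/z_i)$. By their $q$-KZ equations
they are, up to power functions, meromorphic in $(z_2/z_1,z_3/z_2)\in\C^2$. As
in \eqref{disc}, they are holomorphic and independent when one variable is small
and the other has modulus less than $x^{3-4r}$. Expanding in the small variable
and applying \eqref{conn}, we see that $\Rc_{12},\Rc_{23}$ act on them through
$C_1,C_2$. The Yang-Baxter equation follows.

(iv) Composing with $\ev$ gives a VO with trivial $M$, so
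$$\ev\bigl(\eta(\zeta)\Phi^{(a,b)}(z_1)\Phi^{(b,c)}(z_2)\bigr)\big|_{\zeta=x^3}
=\delta_{ac}\,\gamma(a,b)\,\id$$
for some constants $\gamma(a,b)$. For generic $w/z$ the module $V_z\otimes V_w$
is simple, so there is only one intertwiner
$V_z\otimes V_w\otimes V_{x^3z}\to V_w$ up to a scalar. Hence
$\ev_{23}\Rc_{12}(z/w)$ and $\ev_{12}\Rc_{23}(w/x^3z)$ are non-zero multiples of
each other. Apply both to the three-point function of the path $(a,b,c,d)$, with
$z/w=x^{2u}$. This gives \eqref{cross}.

For $a=d=1$ the two columns of $Y$ span the $U_q(\g)$-invariants of
$V\otimes V$. So some $\gamma(1,b)$ is non-zero. Diagonal entries of blocks are
not identically zero, as $C(0)=1$. Equation \eqref{cross} for the paths
$(a,b,a,a)$ and $(a,a,a,d)$ thus shows that $\gamma(a,b)\ne0$ implies
$\gamma(a,a)\ne0$, and that this implies $\gamma(d,a)\ne0$ for all $d$ adjacent
to $a$. Therefore no $\gamma$ vanishes.
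\qed

\section{Identification of the weights}

We now prove Theorem \ref{thm:A}. About $C$ we use nothing but Proposition
\ref{prop:C}. Note that the least positive half-integer in $r\Z$ is $8$, $5$,
$7/2$ for $L=3,4,6$ respectively.

\subsection{Determinants}

Let $\{u\}$ denote $[u]$ with $r$ replaced by $2r$. For real $\alpha$, the
function $K_\alpha(u)=\{\alpha-u\}/\{\alpha+u\}$ has exponent $-\alpha/r$.

\begin{lem}\label{lem:det}
Let $A(u)$ be a matrix of functions having exponents, with $A(0)=1$ and
$A(u)A(-u)=1$. Let $\det A$ have exponent $\kappa$. Suppose that modulo
$2r\Z+\tau\Z$ the poles of $A$ are simple and lie among real points $-\alpha_j$,
with the $|\alpha_j|$ distinct and in $(0,r)$. If $n_j$ is the rank of the
residue at $-\alpha_j$, then
$$\det A=\prod_jK_{\alpha_j}^{n_j},\qquad \sum_jn_j\alpha_j\equiv-r\kappa\pmod{r\Z}.$$
\end{lem}

\proof
At $-\alpha_j$ the inverse $A(-u)$ is regular. Hence $\det A$ has a pole of order
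exactly $n_j$ there, and a zero of that order at $\alpha_j$. So
$\det A/\prod_jK_{\alpha_j}^{n_j}$ is entire, has an exponent, and equals $1$ at $u=0$.
\qed

Let $|a-d|=2$. The scalar $C^{ad}$ has exponent $5/2r$, and poles of orders
$n,n'\le1$ at $1-r,\ 3/2-r$ only. The lemma gives $(1-n)+\frac32(1-n')\in r\Z$.
Hence $n=n'=1$ and $C^{ad}=K_{r-1}K_{r-3/2}$. We put
\begin{equation}\label{varrho}
W=\frac{C}{K_{r-1}K_{r-3/2}},\qquad
\varrho(u)=K_{r-1}(u)K_{r-3/2}(u)\frac{\eta(x^{2u})}{\eta(x^{-2u})}.
\end{equation}
Then $W^{ad}=1$ for $|a-d|=2$. The family $W$ has the exponents \eqref{expo} and
the properties (ii)--(iv). Its poles are simple and lie at
$$u=-1,\quad r-1,\quad -3/2,\quad r-3/2.$$
Let $n_1,n_1',n_2,n_2'$ be the ranks of the residues of $W^{ad}$ at these
points. By the lemma,
\begin{equation}\label{ranks}
n_1+n_1'+\tfrac32(n_2+n_2')\equiv
\begin{cases}2&(|a-d|=1)\\ 5&(1<a=d<L)\end{cases}\pmod{r\Z}.
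\end{equation}

\subsection{Blocks with $|a-d|=1$}

\begin{lem}\label{lem:2}
For $|a-d|=1$, the block $W^{ad}$ is conjugate to $\Wb^{ad}$ by a constant
diagonal matrix. The function $\beta$ in \eqref{cross} for $W$ is constant.
\end{lem}

\proof
Call $W^{b,b\pm1}$ and $W^{b\pm1,b\pm2}$ consecutive. Since $L\ge3$, the block
$A=W^{ad}$ is consecutive to some block $A'$, in one order or the other. Number
the three paths of length three from $b$ to $b\pm2$ so that the two face
operators are $A\oplus1$ and $1\oplus A'$. Suppose that $A(v)$ is a scalar $k$.
The Yang-Baxter equation applied to the first path ${\bf e}$ then reads
\begin{equation}\label{three}
(1\oplus A'(v))\,(A(u+v)\oplus1)\,{\bf e}=k\,(A(u)\oplus1)\,{\bf e}.
\end{equation}

We have $n_2=0$, $n_1\le1$ and $n_1',n_2'\le2$. So \eqref{ranks} forces $n_2'=0$
and $n_1+n_1'=2$. If $n_1'=2$, then $A(1-r)=0$. In that case $A/K_{1-r}$ is
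entire, so $A=K_{1-r}\cdot1$, and \eqref{three} gives
$K_{1-r}(u+v)=K_{1-r}(u)K_{1-r}(v)$. This is absurd. Hence $n_1=n_1'=1$ and
$\det A=K_1K_{1-r}=[1-u]/[1+u]$.

The matrix $M(u)=[1+u]A(u)$ is entire. By unitarity, $M(-u)$ is the adjugate of
$M(u)$. Its off-diagonal entries are therefore odd. They have period $2r$, so
they vanish at $0$ and $r$. Comparing exponents, we find that they equal $o[u]$
and $o'[u]$ with constants $o,o'$. The diagonal entries are exchanged by
$u\mapsto-u$. It follows that $A(r)=A(-r)$ is a scalar $k=\pm1$. Likewise
$A'(r)=k'$.

Take $v=r$ in \eqref{three}. The first component shows that one diagonal entry
of $A$, hence each, is multiplied by $k$ under $u\mapsto u+r$. The second shows
that $k'=k$ if $oo'\ne0$. Put $j=\min(a,d)$ and $\alpha=j+1/2$. Write
$[u]_*=[u]_+$ if $k=-1$ and $[u]_*=[u]$ if $k=1$. Then $M_{jj}(u)/[\alpha+u]_*$
has periods $r,\tau$ and at most one simple pole, so it is constant. Using
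$A(0)=1$ and $\det M(1)=0$ we obtain
\begin{equation}\label{M}
M_{jj}(u)=[1]\frac{[\alpha+u]_*}{[\alpha]_*},\qquad
oo'=\frac{[\alpha+1]_*[\alpha-1]_*}{[\alpha]_*^2}.
\end{equation}
For $k=-1$ these are the values for $\Wb^{ad}$, and $oo'\ne0$. So $k=-1$ passes
from a block to the consecutive ones. It remains to prove $k=-1$ for $W^{12}$
and $W^{21}$.

For these two blocks $\alpha=3/2$, so $oo'\ne0$ for either sign. The
off-diagonal entries of $N^{12}$ are thus non-zero multiples of $[u][u+3/2]$.
Equation \eqref{cross} for the path $(1,1,2,2)$ shows that $\beta$ is constant.
By \eqref{cross} and \eqref{M}, each of the two blocks now gives an off-diagonal
entry of $N^{11}$ which is a non-zero multiple of $[u][u]_*$. But $W^{11}$ is a
$2\times2$ matrix, so unitarity gives
$W^{11}_{bc}(-u)=-W^{11}_{bc}(u)/\det W^{11}(u)$ for $b\ne c$. These entries must
vanish to odd order at $u=0$. Hence $[u]_*=[u]_+$.
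\qed

\subsection{Blocks with $a=d$}

\begin{lem}\label{lem:3}
For $1<a<L$, the block $W^{aa}$ is conjugate to $\Wb^{aa}$ by a constant
diagonal matrix.
\end{lem}

\proof
Crossing relates an off-diagonal entry of $W^{aa}$ to a diagonal entry of a
block already treated. So $W^{aa}_{bc}=k_{bc}\Wb^{aa}_{bc}$ for $b\ne c$, with
constants $k_{bc}\ne0$. These entries have genuine poles at all four points, so
the four ranks are positive, and $n_1=n_2=1$. The entry $W^{aa}_{a,a+1}$ does not
vanish at $1-r$ or at $3/2-r$, so unitarity gives $n_1',n_2'\le2$. Then
\eqref{ranks} forces $n_1'=n_2'=1$.

The four ranks for $\Wb^{aa}$ are also one. Indeed, $\Wb^{aa}(u+r)$ is conjugate
to $\Wb^{aa}(u)$ by a matrix of signs, so $n_i=n_i'$. Crossing gives $n_2=1$.
Then \eqref{ranks} gives $2n_1-2\in r\Z$, that is, $n_1=1$.

Comparing the two rank one residues at $-1$, we find invertible diagonal
matrices $D,D'$ such that $W^{aa}-D\Wb^{aa}D'$ is diagonal. A $3\times3$ matrix
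of rank one is determined by its off-diagonal entries when they are non-zero. So
this difference has no poles. Its entries have the exponents $2(a-1)/r$, $-1/r$
and $-2(a+1)/r$, none of which is an integer. Hence it vanishes. Setting $u=0$
gives $DD'=1$.
\qed

\subsection{Gauge}

Let $k^{ad}_{bc}=W^{ad}_{bc}/\Wb^{ad}_{bc}$ and
$\epsilon(a,b)=\gamma(a,b)\sqrt{S(a)/S(b)}$. Outside the blocks $W^{11}$ and
$W^{LL}$, the $k$'s are constants with $k^{ad}_{bb}=k^{ad}_{bc}k^{ad}_{cb}=1$.
Dividing the two crossing relations, we get
\begin{equation}\label{rot}
\epsilon(d,c)\,k^{ac}_{db}(u)=\beta\,\epsilon(a,b)\,k^{bd}_{ac}(-3/2-u).
\end{equation}
The path $(2,2,2,2)$ gives $\beta=1$. For $b=a\pm1$, the paths $(a,b,a,a)$ and
$(a,a,a,b)$ give $k^{aa}_{ab}k^{aa}_{ba}=\epsilon(a,b)/\epsilon(b,a)$. One of
$a,b$ differs from both $1$ and $L$, so $\epsilon$ is symmetric. Multiplying
$\Phi^{(a,b)}$ and $\Phi^{(b,a)}$ by the same $\epsilon(a,b)^{-1/2}$, we arrange
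that $\epsilon=1$ for all adjacent $a,b$.

Now \eqref{rot} says that $k$ is invariant under rotation of the face. Hence
$k=1$ for each face with two equal opposite corners, except possibly the faces
whose heights are all $1$ or all $L$. For these two, $k=1$ follows from the
off-diagonal part of unitarity. The remaining faces are the rotations of
$(j,j,j+1,j+1)$. For each $j$ they share one value of $k$, whose square is $1$.
Changing the signs of $\Phi^{(2,2)},\dots,\Phi^{(L,L)}$ in turn makes these
values $1$, and affects no other face. Thus $W=\Wb$, and Theorem \ref{thm:A} is proved.
\qed

\section{Deformed Virasoro algebra}

In this section we write
$$\sh_k=x^k-x^{-k},\qquad \ch_k=x^k+x^{-k},\qquad \ch(\zeta)=\zeta+\zeta^{-1}.$$
The symbol $\doteq$ means equality up to a non-zero constant.

\subsection{Currents attached to modules}

Let $H=V(\Lambda_0)$, with highest weight vector $\ket0$. For a finite
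dimensional module $M$ we consider intertwiners of the two types
$$\phi_M(z):H\to H\otimes M_z,\qquad \psi^*_M(z):M_z\otimes H\to H.$$
The anti-isomorphism $U_q\to U_{q^{-1}}$ given by $e_i\leftrightarrow f_i$,
$t_i\mapsto t_i^{-1}$ reverses the coproduct. Transposition therefore turns the
$\phi$'s for $q^{-1}$ into the $\psi^*$'s for $q$. It reverses tensor products,
inverts spectral parameters, and takes $V$ to $V$. Our arguments about $\phi$
are algebraic and hold for $q>1$ too, so we give them only for $\phi$.

Let $V^{(i)}$ be the fundamental modules. We normalize them so that $V^{(1)}=V$
and their Drinfeld polynomials all have the same root.

\begin{lem}\label{lem:one}
Let $M$ be simple with highest weight $\lambda$. Then $\phi_M$ and $\psi^*_M$
are unique up to scalars. They are zero if
$\dim M<\prod_i(\dim V^{(i)})^{\lambda(i)}$.
\end{lem}

\proof
Let $\phi_M\ne0$, and write $\phi_M(1)\ket0=\sum_ju_j\otimes m_j$ with both
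families independent. This vector is killed by the $e_i$, so both spans are
stable under the $e_i$ and $t_i$. The module $M$ stays simple over the Borel
subalgebra (see \cite{HJ}), so the $m_j$ span $M$.

Let $J\subset H$ be spanned by the lowest degree terms of the linear
combinations of the $u_j$. It is stable under the $e_i$ and has the classical
character of $M^*$. Its part of classical weight $-\lambda$ is thus a line,
killed by the positive imaginary root vectors. Each classical weight space of
$H$ is an irreducible Fock space for the imaginary root vectors \cite{FJ}. Hence
this line is spanned by the extremal vector $u_{-\lambda}$.

It follows that the coefficient of $u_{-\lambda}$ in $\phi_M(1)\ket0$ is
non-zero for every non-zero $\phi_M$. This proves uniqueness. Moreover $J$
contains the Demazure module generated by $u_{-\lambda}$, whose dimension is
$\prod_i(\dim V^{(i)})^{\lambda(i)}$ \cite{FL}.
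\qed

Call a simple module $M$ {\it admissible} if non-zero $\phi_M,\psi_M^*$ exist.
Following \cite{JMOh}, define
\begin{equation}
T_M(z)=(1\otimes\psi_M^*(z))(\phi_M(z)\otimes1):\quad
H\otimes H\to H\otimes M_z\otimes H\to H\otimes H.
\end{equation}
Its Fourier coefficients are well defined and commute with $U$. It is non-zero,
since the components of $\phi_M$ are independent by the simplicity of $M$.

For currents $A(z),B(z)$, suppose that a Laurent series $g$ makes the matrix
elements of $g(z_2/z_1)A(z_1)B(z_2)$ rational, regular at $z_2=cz_1$, and not
all zero there. We denote the value at $(z,cz)$ by $A(z)\circ B(cz)$. Up to a
non-zero constant it does not depend on $g$.

\begin{lem}\label{lem:fus}
Let $M,M'$ be admissible. Suppose either that $M''=M\otimes M'_c$ is simple, or
that $M,M'$ are fundamental and $M\otimes M'_c$ has length two with small factor
$M''$. Then $M''$ is admissible and
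$$T_M(z)\circ T_{M'}(cz)\doteq T_{M''}(z).$$
\end{lem}

\proof
The module $M\otimes M'_\zeta$ is generically simple. By Lemma \ref{lem:one},
the leading term of $\phi_M(z_1)\phi_{M'}(z_2)$ is a scalar series times a
polynomial vector in $\zeta$ with no zeros on $\C^\times$. Dividing by the
series gives an intertwiner $\phi_{12}$ with Laurent polynomial matrix elements,
non-zero at $\zeta=c$. Define $\psi^*_{12}$ likewise. Then
$T_M(z_1)T_{M'}(z_2)$ is a scalar series times
$(1\otimes\psi^*_{12})(\phi_{12}\otimes1)$. This settles the first case.

In the second case the other composition factor has neither type of
intertwiner, by Lemma \ref{lem:one}. If $M''$ is a submodule, then $\phi_{12}$
takes values in it, and $\psi_{12}^*$ is non-zero on it. If $M''$ is a quotient,
then $\psi^*_{12}$ factors through it, and $\phi_{12}$ has non-zero projection to it.
\qed

\subsection{The defining relation}

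The DVA of type $A_2^{(2)}$ \cite{BL,HJKOS} is generated by the coefficients of
$T(z)=\sum_nT_nz^{-n}$, subject to
\begin{multline}\label{DVA}
f(\zeta)T(z_1)T(z_2)-f(\zeta^{-1})T(z_2)T(z_1)\\
=k_3\bigl(\delta(x^3\zeta)-\delta(x^{-3}\zeta)\bigr)
+k_2\bigl(\delta(x^2\zeta)T(xz_2)-\delta(x^{-2}\zeta)T(x^{-1}z_2)\bigr).
\end{multline}
Here $\zeta=z_2/z_1$, $\delta(z)=\sum_{n\in\Z}z^n$ and
$$
f(\zeta)=\Exp\Bigl(-\frac{\sh_r\sh_{r-1}}{\ch_1-1};\zeta\Bigr),\qquad
k_3=\frac{\sh_{r+1/2}\sh_r\sh_{r-1}\sh_{r-3/2}}{\sh_{1/2}\sh_1\sh_{3/2}},\qquad
k_2=\frac{\sh_r\sh_{r-1/2}\sh_{r-1}}{\sh_{1/2}\sh_1}.
$$
A highest weight vector is killed by the $T_n$ with $n>0$, and its weight is its
$T_0$-eigenvalue. The weights called $\lambda_{1,a}$ in \cite{HJKOS} are
$$
\ell_a=\ch_{2a(r-1)-r}-\frac{\sh_{r-1/2}}{\sh_{1/2}};\qquad\mbox{in particular}\quad
\ell_1=-\frac{(\ch_1-1)\sh_{r-3/2}}{\sh_{1/2}}.
$$

Let $\phi=\phi_V$ have leading term $y$. Let $\psi^*=\psi^*_V$ have as leading
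term the $U_q(\g)$-invariant functional $y^*$ with $y^*(y)=1$.

\begin{thm}\label{thm:DVA}
For $\g=E_8,E_7,E_6$, the current
$T(z)=\ell_1(1\otimes\psi^*(z))(\phi(z)\otimes1)$ satisfies \eqref{DVA} on
$H\otimes H$.
\end{thm}

\proof
In the present notation,
\begin{equation}\label{nu}
\mu=\frac{\ch_{r-5/2}}{\ch_1-1},\qquad
\nu:=\ch(q)-\mu=\frac{\sh_{r-1}\sh_{1/2}}{\ch_1-1},\qquad
d_\g=\frac{\sh_{r+3/2}\sh_{4-r}\ch_1}{\sh_{r-3/2}\sh_{r-1}},
\end{equation}
where $d_\g$ is the quantum dimension of the adjoint module. In appendix B.1 we
show that
\begin{equation}\label{TT}
T(z_1)T(z_2)=\ell_1^2\,\zeta^2\,\Exp(\ch_{r+3/2}\,\mu;\zeta)\,P(z_1,z_2).
\end{equation}
Here $P$ has symmetric Laurent polynomial matrix elements, and its vacuum
expectation value is
\begin{equation}\label{Pi}
\Pi(\zeta)=(\ch(q^{h+1}\zeta)-\mu)(\ch(q^{-h-1}\zeta)-\mu)+\nu^2d_\g.
\end{equation}
We have
$\ch_{r+3/2}\ch_{r-5/2}-\sh_r\sh_{r-1}=\ch_4+\ch_1=(\ch_1-1)(\ch_2+\ch_3)$. Hence
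\begin{equation}\label{fTT}
f(\zeta)T(z_1)T(z_2)=\frac{\ell_1^2\,P(z_1,z_2)}{(\ch(\zeta)-\ch_2)(\ch(\zeta)-\ch_3)}.
\end{equation}
Since $P$ is symmetric, the left side of \eqref{DVA} is the difference of the
expansions of \eqref{fTT} in $\zeta$ and in $\zeta^{-1}$. For
$\sh_k/(\ch(\zeta)-\ch_k)$ this difference is
$\delta(x^k\zeta)-\delta(x^{-k}\zeta)$. By (R2) and Lemma \ref{lem:fus},
$$P(z,x^3z)=\Pi(x^3)\,\id,\qquad P(x^{-1}z,xz)=\Pi(x^2)\,T(z)/\ell_1.$$
Substituting \eqref{nu} in \eqref{Pi} and expanding, we find
$$
\Pi(x^3)=\nu(\ch_{r+9/2}-\mu+\nu d_\g)=\nu\,\frac{\sh_{5/2}\sh_r\sh_{r+1/2}}{\sh_{r-3/2}},
$$
$$
\Pi(x^2)=\Pi(x^3)+\nu\,\sh_{5/2}\sh_r=\nu\,\frac{\sh_{5/2}\sh_r\sh_{r-1/2}\ch_1}{\sh_{r-3/2}}.
$$
As $\ch_3-\ch_2=\sh_{5/2}\sh_{1/2}$, these say that
$\ell_1^2\Pi(x^3)=k_3\sh_3(\ch_3-\ch_2)$ and
$\ell_1\Pi(x^2)=k_2\sh_2(\ch_2-\ch_3)$. This is \eqref{DVA}.
\qed

\subsection{The eight currents}

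From now on $\g=E_8$, so that $x=q^{10}$ and $x^{2r}=q^{32}$. The nodes
$1,\dots,7$ form a chain, and $8$ is joined to $5$. By \eqref{DVA}, the matrix
elements of
$${\bf T}(z_1,\dots,z_n)=\prod_{i<j}f(z_j/z_i)\cdot T(z_1)\cdots T(z_n)$$
are symmetric rational functions. On $(\C^\times)^n$ they have at most simple
poles, at $z_i/z_j=q^{\pm20},q^{\pm30}$. Put
$T[j_1,\dots,j_n](z)={\bf T}(q^{j_1}z,\dots,q^{j_n}z)$. The fused currents of
\cite[section 5]{HJKOS} are
\begin{align*}
&T_{(n)}=T[6n-6,6n-18,\dots,6-6n],\qquad T_{(0)}=\id,\\
&T^{(i)}=T[i-1,i-3,\dots,1-i]\qquad(1\le i\le5),\\
&T^{(6)}=T[11,-1,-3,-5],\qquad T^{(7)}=T_{(2)},\qquad T^{(8)}=T[9,-3,-5].
\end{align*}

\begin{thm}\label{thm:E8}
Every $V^{(i)}$ is admissible, and the following hold on $H\otimes H$.
\begin{enumerate}
\item[(i)] $T^{(i)}\doteq T_{V^{(i)}}$ for $1\le i\le8$.
\item[(ii)] $T_{(n)}\doteq T_{(5-n)}$ for $0\le n\le5$.
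\item[(iii)] If $j,\dots,k$ are the neighbours of $i$ in the diagram $E_8$, then
$$T^{(i)}(qz)\circ T^{(i)}(q^{-1}z)\doteq T^{(j)}(z)\circ\cdots\circ T^{(k)}(z),\qquad
T^{(i)}(q^{15}z)\circ T^{(i)}(q^{-15}z)\doteq\id.$$
\end{enumerate}
\end{thm}

\proof
We first check that these fused currents are non-zero. If
${\bf T}(z_1,\dots,z_n)$ vanishes at a point, then so does
${\bf T}(z_0,z_1,\dots,z_n)$ for all $z_0$. The residue of the latter at
$z_0=q^{30}z_1$ is a non-zero multiple of
${\bf T}(z_2,\dots,z_n)\prod_{i\ge2}\varphi(z_i/z_1)$, where
$$
\varphi(z)=f(q^{-30}z)f(z)=
\frac{(1-q^2z)(1-q^{12}z)(1-q^{-32}z)(1-q^{-42}z)}{(1-z)(1-q^{-10}z)(1-q^{-20}z)(1-q^{-30}z)}.
$$
Let $z_1$ carry the smallest exponent $j_1$. In our lists no two exponents
differ by $0,10,20,30,32$ or $42$. So the factors $\varphi$ are finite and
non-zero, and induction on $n$ proves the claim. Consequently
$$T[j_1,\dots,j_n](z)\doteq T(q^{j_1}z)\circ T[j_2,\dots,j_n](z).$$

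Write $i_s$ for $V^{(i)}_{q^s}$. By the denominator formula of \cite{Fu}, each
of the following products corresponds to a simple pole. The arrow points to the
small factor given by Dorey's rule.
$$
\begin{array}{llll}
1_i\otimes i_{-1}\to(i+1)_0\ \ (i\le4),&1_{11}\otimes3_{-3}\to6_0,&
1_6\otimes1_{-6}\to7_0,&1_9\otimes2_{-4}\to8_0,\\[1mm]
1_{12}\otimes7_{-6}\to7_0,&1_{18}\otimes7_{-6}\to1_0,&1_{24}\otimes1_{-6}\to\C.&
\end{array}
$$
By Lemma \ref{lem:fus}, the first row gives admissibility and (i). The second
row gives in turn $T_{(3)}\doteq T_{V^{(7)}}$, $T_{(4)}\doteq T_V$ and
$T_{(5)}\doteq\id$. This is (ii).

By the $T$-system for modules \cite{Na}, $i_1\otimes i_{-1}$ has two composition
factors. They are a Kirillov-Reshetikhin module and the small factor
$j_0\otimes\cdots\otimes k_0$. By (R2), $i_{15}\otimes i_{-15}$ has length two
with small factor $\C$. Lemma \ref{lem:fus} now gives (iii).
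\qed

Part (iii) is the `$T$-system' of \cite{HJKOS}. The absent term is the
Kirillov-Reshetikhin module, which has no intertwiner by Lemma \ref{lem:one}.

\subsection{Multiplicity spaces}

As in the coset construction at $q=1$ \cite{GKO,KW}, we have
\begin{equation}
H\otimes H=\bigoplus_{a=1}^3\Omega_a\otimes V(\lambda_a).
\end{equation}
A $U$-highest weight vector of degree $n$ in the $a$-th summand is given the
grade $D=n-\Delta_a$. Then $\Omega_a$ has the character of the irreducible
Virasoro module with $c=1/2$ and lowest grade $D_a=0,\,1/16,\,1/2$. Let $\ket a$
be its vector of lowest grade. The DVA acts on $\Omega=\bigoplus_a\Omega_a$.

\begin{thm}\label{thm:irr}
For every $0<x<1$, $\Omega_a$ is the irreducible DVA module of highest weight $\ell_a$.
\end{thm}

Decompose $1\otimes\phi(z)=\sum_{|a-b|\le1}X^{(a,b)}(z)\otimes\Phi^{(a,b)}(z)$,
and let $X=\sum X^{(a,b)}$ act on $\Omega$. The next relation is proved in
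appendix B.2. It has the form of the relation for a deformed primary field \cite{Kad}.

\begin{prop}\label{prop:TX}
Let $B$ act on $\Omega_a$ as $(-1)^{a-1}x^{2rD}$. There are constants $g_k,g_k'$
with $g_0=g'_0=1$ such that
\begin{multline}\label{TX}
\sum_{k\ge0}\bigl(g_kz^kT_{n-k}X(z)-g'_kz^{-k}X(z)T_{n+k}\bigr)\\
=-\sh_{r-1}z^n\bigl(q^nBX(z)B^{-1}-q^{-n}B^{-1}X(z)B\bigr).
\end{multline}
\end{prop}

\noindent{\it Proof of Theorem \ref{thm:irr}.}\quad
{\it Step 1: generation.} The degree-raising Fourier components of $\phi$
generate $H$ from $\ket0$. Indeed, they produce $f_0\ket0$ because $e_0y\ne0$,
and the intertwining relation then shows that the space they generate is stable
under the $f_i$. Furthermore $\ket0\otimes H$ generates $H\otimes H$ under the $f_i$.

For $a=1,2$, the summand $\ket{a+1}\otimes V(\lambda_{a+1})$ starts in degree
$a$. All vectors of smaller degree lie in $\sum_{b\le a}\ket b\otimes V(\lambda_b)$.
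So some component of $1\otimes\phi$ must connect these to it. Since $X$ changes
the height by at most one, $\bra{a+1}X(z)\ket a\ne0$.

{\it Step 2: highest weights.} Let $\xi$ be a covector of grade $D'$ on a
submodule of $\Omega_a$ containing the coefficients of $X^{(a,b)}(z)\ket b$.
Suppose that $\xi T_n=0$ for $n<0$, $\xi T_0=\ell'\xi$, and
$\xi X(z)\ket b\ne0$. If $\ell$ is the weight of $\ket b$, then \eqref{TX} with
$n=0$ gives
\begin{equation}\label{jump}
\ell'-\ell=(-1)^{a-b-1}\,\sh_{3/5}\,\sh_{2r(D'-D_b)}.
\end{equation}
The weight of $\ket1$ is $\ell_1$ by definition. By Step 1 and \eqref{jump}, the
next two weights increase by $\sh_{3/5}\sh_{1/5}$ and $\sh_{3/5}\sh_{7/5}$. They
are therefore $\ell_2$ and $\ell_3$.

{\it Step 3: no other weights occur.} On a highest weight vector of weight
$\ell$, the expectation value of ${\bf T}(z_1,\dots,z_n)$ is a universal monic
polynomial of degree $n$ in $\ell$. This follows by induction, since it tends to
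$\ell\langle{\bf T}(z_2,\dots,z_n)\rangle$ as $z_1\to0,\infty$, and its residues
involve fewer currents. So $T_{(3)}\doteq T_{(2)}$ imposes one cubic equation on
the highest weights of all subquotients of $\Omega$. Its roots are the distinct
numbers $\ell_1,\ell_2,\ell_3$.

{\it Step 4: irreducibility.} Let $\Omega'$ be the submodule generated by the
$\ket a$. Let $\Omega''$ be the span of $\Omega'$ and of its images under the
coefficients of the $X^{(a,b)}$. It is a submodule, by \eqref{TX} and induction
on the power of $z$.

Suppose that $\Omega''_a\ne\Omega'_a$. Choose a $T_0$-eigencovector $\xi$ on the
lowest grade $D'$ of $\Omega''_a/\Omega'_a$. Then $\xi T_n=0$ for $n<0$, and
$\xi X(z)$ is non-zero on $\Omega'$. For $n<0$ and $v\in\Omega'$, relation
\eqref{TX} expresses $\xi X(z)T_nv$ through values of $\xi X(z)$ in smaller
grades. Hence $\xi X(z)\ket b\ne0$ for some $b$ adjacent to $a$. Now
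$D'\ge D_a+1$, so $D'-D_b\ge9/16$. Equation \eqref{jump} and Step 3 give
$$|\sh_{3/5}\sh_{9/5}|\le\ell_3-\ell_1=|\sh_{3/5}|\,(|\sh_{1/5}|+|\sh_{7/5}|)<|\sh_{3/5}\sh_{8/5}|,$$
which is false. So $X$ preserves $\Omega'$.

The space $\bigoplus_a\Omega'_a\otimes V(\lambda_a)$ is thus stable under $U$ and
$1\otimes\phi$. By Step 1, $\Omega'=\Omega$. The same argument applies to the
right action on the graded dual, with $f_0y\ne0$ in Step 1. So both $\Omega_a$
and its dual are generated by their lowest line, and $\Omega_a$ is irreducible.
\qed

\begin{cor}\label{cor}
For $r=8/5$ and every $0<x<1$, the irreducible DVA modules of highest weights
$\ell_1,\ell_2,\ell_3$ have the three Ising characters. On them
$$T_{(3)}\doteq T_{(2)},\qquad T_{(4)}\doteq T_{(1)},\qquad T_{(5)}\doteq\id,$$
with constants independent of the module.
\end{cor}

In \cite{HJKOS} this truncation is conjectured on the cohomology $H^0(C_{l,k})$
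of a Felder complex. A standing assumption there is that the other cohomologies
vanish. Under it, $H^0(C_{1,a})$ and $H^0(C_{2,4-a})$ have the character of
$\Omega_a$ and highest weight $\ell_a$. They are then isomorphic to $\Omega_a$,
and the corollary applies to them.

\Remark
The constants are ratios of highest weight expectation values. For example, in
the free field realization of \cite{HJKOS},
$$\langle T_{(3)}\rangle=\ell^3+\frac{[11]_q}{[5]_q}
\Bigl(3+\frac{[10]_q[18]_q}{[2]_q[6]_q}\Bigr)\ell^2+\cdots.$$
Adding the three roots in Step 3 gives
$T_{(3)}=\frac{[13]_q[18]_q}{[2]_q[3]_q}\,T_{(2)}$. The constant printed in the
preprint \cite{HJKOS} has $[19]_q$ in place of $[13]_q$, apparently by a misprint.

\section{Discussion}

The $q$-KZ equation only guarantees the period $2r$ for the $E$-type weights.
Section 4 shows that at level two they already have period $r$, up to signs.
The four poles in (R1) then pair off into the two poles of the $A_2^{(2)}$
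weights. In this way an exceptional algebra produces a model of rank one.

Theorems \ref{thm:A} and \ref{thm:irr} put the dilute $A_3$ model in the
framework which \cite{JMOh} set up for the Andrews-Baxter-Forrester models. In
that framework the operators $T_M$ create the particles. The eight currents thus
correspond to the eight nodes of the Dynkin diagram.

We have not addressed the infinite lattice limit of the corner transfer matrix,
nor the exactness of the Felder complex. No theorem above depends on either. For
$E_7$ and $E_6$ we have treated only the weights in the root lattice.

\appendix

\section{Proof of Lemma \ref{lem:dim}}

We follow the idea of \cite{TK}. Put $\lambda=\lambda_d$ and
$\lambda'=\lambda_a$. The products of VO's are independent, so it suffices to
bound the generic dimension of $I_{\lambda'\lambda}(V_{z_1}\otimes V_{z_2})$ by
their number. This space is the kernel of a matrix polynomial in $\zeta$. It
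therefore has a polynomial basis whose values at $\zeta=0$ are independent. Let
$v$ be one of these values.

In the weight $\bar\lambda-\bar\lambda'$, the operators $e_0^{\lambda'(0)+1}$
and $f_0^{\lambda(0)+1}$ have the same kernel. Letting $\zeta\to0$ in both
conditions gives
\begin{equation}\label{lim}
(e_0^{\lambda'(0)+1}\otimes1)v=0,\qquad(1\otimes f_0^{\lambda(0)+1})v=0.
\end{equation}
The conditions with $i\ne0$ say that $v$ is the leading term of a $U_q(\g)$-map
$\varphi:L(\lambda)\to L(\lambda')\otimes V\otimes V$. Write
$\varphi=\sum_k(\varphi'_k\otimes1)\varphi_k$, where
$$\varphi_k:L(\lambda)\to L_k\otimes V,\qquad\varphi'_k:L_k\to L(\lambda')\otimes V,$$
the $L_k$ are simple, and both families are independent.

The map $\bra{\lambda'}\otimes e_0^{\lambda'(0)+1}\otimes1$ commutes with the
$f_i$, $i\ne0$. By \eqref{lim} it kills the image of $\varphi$. Hence
$e_0^{\lambda'(0)+1}$ kills the leading term of every $\varphi'_k$. This forces
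the highest weight of $L_k$ to be dominant of level two, and $\varphi'_k$ to
come from a VO.

Next, $(1\otimes1\otimes f_0^{\lambda(0)+1})\varphi\ket\lambda$ is killed by the
$e_i$, $i\ne0$. Its leading term is zero by \eqref{lim}, so it vanishes. Hence
$f_0^{\lambda(0)+1}$ kills the leading term of every $\varphi_k$, and
$\varphi_k$ also comes from a VO. Thus $v$ lies in the span of the constant
terms of the products of VO's.
\qed

\section{Level one calculations}

Let $\pi$ be the $U_q(\g)$-invariant projection of $V$ onto $\C y$. We shall
twice meet the equation
\begin{equation}\label{quad}
w^2\,\xi e_0^2-[2]_q\,wz\,e_0\xi e_0+z^2e_0^2\,\xi=0
\end{equation}
for $\xi\in\C\,\id+\C\pi$. It is non-trivial only on $v_\theta$. We have
$e_0v_\theta=y_0$ and $e_0y_0=[2]_qv_{-\theta}$. The vector $\pi y_0$ is $y_0$
minus the combination of the other $y_j$ which makes it killed by the $e_i$,
$i\neq0$. By the meaning of $\mu$, this gives $e_0\pi y_0=\nu v_{-\theta}$.
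Hence the solutions of \eqref{quad} are the multiples of
\begin{equation}\label{xi}
\nu\,\id+(\ch(w/z)-\ch(q))\,\pi.
\end{equation}

\subsection{Proof of \eqref{TT} and \eqref{Pi}}

Let $\coev=y\otimes y+\omega$ span the trivial submodule of
$V_z\otimes V_{q^{-h}z}$, with $\omega$ in the square of the adjoint module.
Normalize $\ev(y\otimes y)=1$. Then $(\ev\otimes1)(1\otimes\coev)$ is an
intertwiner fixing $y$, so it is the identity. The adjoint module is orthogonal,
so $\ev(\omega)=d_\g$.

The leading term of $\phi(z_1)\phi(z_2)$ has the form $(1\otimes\xi)\coev$ and
is killed by $e_0^2$. We move $e_0$ to the second factor by
$(e_0\otimes1)\coev=-q^{-h}(t_0\otimes e_0)\coev$. This yields \eqref{quad} with
$w=q^{-h-1}z_1$ and $z=z_2$. So the leading term is
$$q^{h+1}\zeta F(\zeta)\,v(\zeta),\qquad
v(\zeta)=(\ch(q^{h+1}\zeta)-\mu)\,y\otimes y+\nu\,\omega,$$
for a power series $F$ with $F(0)=1$. By uniqueness,
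$\Rc(z)v(1/z)=\Gamma(z)v(z)$ with $\Gamma$ rational.

At level one the step in the $q$-KZ equation is $p_1=q^{2h+2}$. Since $Z$ fixes
$y\otimes y$ and $\omega$, we have $Zv(\zeta)=v(\zeta)=v(1/p_1\zeta)$. The
equation therefore becomes
$$p_1F(p_1\zeta)=\rho^+(p_1\zeta)\,\Gamma(p_1\zeta)\,F(\zeta).$$
In particular $\Gamma(0)=q^{2h+4}$. By (R1) and unitarity, $\Gamma(z)$ is then
the product of $(z-q^s)/(1-q^sz)$ over a subset of $\Sigma$. The elements of
$\Sigma$ add up to $2h+4$, so all four factors occur. Thus
$$\Gamma(z)=q^{2h+4}\,\Exp\bigl((q-q^{-h-1})(1+q^h)\mu;z\bigr),$$
and (R3) gives $F(\zeta)=\Exp(q^{h+1}\mu;\zeta)$.

By transposition, the leading term of $\psi^*(z_1)\psi^*(z_2)$ is
$$q^{-h-1}\zeta\,\Exp(q^{-h-1}\mu;\zeta)\,v^*(\zeta),\qquad
v^*(\zeta)=\nu\,\ev+(\ch(q^{-h-1}\zeta)-\ch(q))\,y^*\otimes y^*.$$
Moreover $v^*(z)\Rc(z)=\Gamma(z)v^*(1/z)$, because $\Gamma$ is unchanged under
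$(q,z)\mapsto(q^{-1},z^{-1})$.

Let $P$ be the composition of the intertwiners with leading terms $v$ and $v^*$.
Its matrix elements are Laurent polynomials. It is symmetric, because the two
factors $\Gamma$ cancel. Its vacuum expectation value is $v^*(v)=\Pi$. Since
$q^{h+1}=x^{r+3/2}$, we obtain \eqref{TT}.
\qed

\subsection{Proof of Proposition \ref{prop:TX}}

Consider an intertwiner $V_w\otimes H\to H\otimes V_z$. The intertwining
relations express its matrix elements through its leading term
$\xi\in{\rm End}\,V$, with Laurent polynomial coefficients. This $\xi$ commutes
with $U_q(\g)$, and $\bra0e_0^2=0$ gives \eqref{quad}.

The products $\psi^*(w)\phi(z)$ and $\phi(z)\psi^*(w)$ are such intertwiners.
Their leading terms are $\pi+O(z/w)$ and $\pi+O(w/z)$. By \eqref{xi}, there are
series $g(z/w)$ and $g'(w/z)$ with constant term $1$ which multiply them into
the two expansions of one rational intertwiner $\Xi(w,z)$, with leading term
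$$\pi+\frac{\nu\,\id}{\ch(w/z)-\ch(q)}.$$
The only poles of $\Xi$ in $\C^\times$ are $w=q^{\pm1}z$. The residues of
$\Xi\,dw/w$ there are $\pm\nu(q-q^{-1})^{-1}{\cal L}_\pm$, where ${\cal L}_\pm$ is
the intertwiner $V_{q^{\pm1}z}\otimes H\to H\otimes V_z$ with leading term $\id$.

As in \cite{Mi}, these intertwiners come from the universal $R$ matrix $\cal R$.
Its Cartan part acts on a pair of weights $\Lambda,\Lambda'$ by
$q^{-(\Lambda,\Lambda')}$. On $V_z\otimes H$ this includes the substitution
$z\mapsto q^{-1}z$, and what remains of $\cal R$ has leading term $\id$. So the
braiding is this substitution followed by ${\cal L}_-$. The inverse braiding
gives ${\cal L}_+$ in the same way.

Let $B$ be the braiding of $H\otimes H$. Naturality with respect to $\phi$,
together with $(\Delta\otimes1){\cal R}={\cal R}_{13}{\cal R}_{23}$ and
$(1\otimes\Delta){\cal R}={\cal R}_{13}{\cal R}_{12}$, gives
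$$(1\otimes{\cal L}_\pm)(\phi(q^{\pm1}z)\otimes1)=B^{\pm1}(1\otimes\phi(z))B^{\mp1}.$$
Now apply the residue theorem to
$\ell_1(1\otimes\Xi(w,z))(\phi(w)\otimes1)\,w^{n-1}dw$. Since
$\ell_1\nu/(q-q^{-1})=-\sh_{r-1}$, we get \eqref{TX} with this $B$.

It remains to compute $B$. On a component $V(\Lambda)$ of $H\otimes H$, its
square is $q^{2(\Lambda_0,\Lambda_0+2\rho)-(\Lambda,\Lambda+2\rho)}=x^{4rD}$
\cite{Dr}. So $Bx^{-2rD}$ is an involution of each graded piece of $\Omega_a$.
It is continuous in $q\in(0,1]$, and at $q=1$ it is the flip. The flip commutes
with the coset Virasoro algebra, so it is a sign on each $\Omega_a$, equal to
$+1$ on $\Omega_1$. The odd operators $u\otimes1-1\otimes u$
($u\in\widehat\g$) change the height by at most one. They must connect all three
summands, since $H\otimes H$ is irreducible over $\widehat\g\oplus\widehat\g$.
So the signs alternate, and by continuity $B=(-1)^{a-1}x^{2rD}$ for all $q$.
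\qed

\end{document}
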